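# Sharp growth dichotomies for hereditary classes of relational structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oudrar and Pouzet proved that the profile of a hereditary class of ordered relational structures is eventually polynomial or at least exponential. We remove the order hypothesis. In a finite signature of arity at most $k$, the profile of any hereditary class is eventually a quasi-polynomial or at least $n^{-O(1)}\exp(\pi\sqrt{2n/(3(k-1))})$, and the exponent is optimal. For ordered structures we find the exact lower bound for all $k$ and $n$. We also prove the quasi-polynomiality conjecture of Pouzet and Thiéry and the finite basis conjecture of Oudrar and Pouzet.

## 1. Introduction

A class $\mathscr C$ of finite relational structures is *hereditary* if it is closed under isomorphism and induced substructures. Its *profile* $\varphi_{\mathscr C}(n)$ counts its $n$-element members up to isomorphism. The *age* of a structure $M$ is the class of finite structures embeddable in $M$, and $\varphi_M$ is the profile of the age. The *kernel* of $M$ is the set of points whose deletion changes the age.

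A *monomorphic decomposition* of $M$ is a partition such that the isomorphism type of a finite subset depends only on how many points it has in each part. It is *finite* if it has finitely many parts. A structure is *ordered* if a specified relation is a linear order.

### Previous results

*Ordered structures.* Oudrar and Pouzet [1, 2] proved the polynomial/exponential dichotomy in every finite signature. The sharp lower bound was known in arity two, where it is the Fibonacci sequence (Balogh, Bollobás and Morris [3]; Klazar [4]). Hančl and Klazar [5] found it for two-coloured 3-uniform hypergraphs and $n\ge23$.

Oudrar and Pouzet also proved that the ordered structures without a finite monomorphic decomposition have a finite basis under embeddability. They conjectured that the order is unnecessary.

*Arbitrary structures.* Pouzet showed that the profile of a structure with bounded arities or finite kernel grows either polynomially or faster than every polynomial (see [6]). Pouzet and Thiéry [7] conjectured that in the first case it is eventually a quasi-polynomial, that is, a polynomial with periodic coefficients. They proved this for structures with a finite monomorphic decomposition. Falque and Thiéry [8] proved it for orbit profiles of permutation groups.

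Improving bounds of Macpherson [9], a jump from polynomial growth to the partition function was proved for graphs by Balogh, Bollobás, Saks and Sós [10], and for orbit profiles by Braunfeld [11]. Braunfeld asked whether it holds for all hereditary classes in a finite signature [11, Question 1].

### New results

Fix $k\ge2$, and put $h=k-1$ and $\beta=\pi\sqrt{2/(3h)}$.

**Theorem 1.** *Let $\mathscr C$ be a hereditary class in a finite signature with arities at most $k$. Then either*

*(a) $\varphi_{\mathscr C}$ is eventually a quasi-polynomial, or*

*(b) there is $c$ such that $\varphi_{\mathscr C}(n)\ge n^{-c}e^{\beta\sqrt n}$ for all large $n$.*

*Some class of $k$-uniform hypergraphs satisfies (b) and has $\varphi_{\mathscr C}(n)\le(n+1)e^{\beta\sqrt n}$.*

So the jump to the partition function holds up to a polynomial factor in arity two, and fails in every higher arity.

**Theorem 2** (the Pouzet–Thiéry conjecture). *Let $R$ be a relational structure, in any signature, whose profile is bounded by a polynomial. If $R$ has bounded arities or finite kernel, then $\varphi_R$ is eventually a quasi-polynomial.*

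For $r\ge1$ let
$$g_r(n)=\sum_{0\le j\le n/r}\binom{n-(r-1)j}{j}.$$
Thus $g_r(n)=1$ for $n<r$, and $g_r(n)=g_r(n-1)+g_r(n-r)$ otherwise.

**Theorem 3.** *Let $\mathscr C$ be a hereditary class of ordered structures in a finite signature with arities at most $k$. Then either $\varphi_{\mathscr C}$ is eventually a polynomial, or $\varphi_{\mathscr C}(n)\ge g_k(n)$ for every $n$. Some such class has profile exactly $g_k$.*

**Theorem 4** (Conjecture 1 of [1]). *In each finite signature there are finitely many pairwise incomparable structures without a finite monomorphic decomposition such that every structure without one embeds one of them.*

### Sources of ideas

The relations $\simeq_t$ below and the Ramsey argument for Theorem 4 come from [1, 2]. Lemma 5 extends a theorem of [7] from points to cells. Our limit types are the types supporting infinite arrays of Laskowski and Terry [12], and the base case of Theorem 7 is close to their theory of mutual algebraicity. Two-level arrays related to those of Lemma 12 were used by Braunfeld and Laskowski [13].

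## 2. Conventions and quoted results

Outside Section 6, signatures are finite with arities at most $k$.

All *types* are quantifier-free, and $\bar a\equiv_A\bar b$ means that $\bar a$ and $\bar b$ have the same type over $A$. *Definable* means first-order definable with parameters. Tuples have distinct entries and are identified with their underlying sets when convenient. In parameter sets, juxtaposition means union. An isomorphism *over $C$* fixes $C$ pointwise. To *name* a point is to add a unary predicate that holds only there.

We freely extract indiscernible sequences by Ramsey's theorem and compactness. Nonprincipal ultraproducts over $\mathbb N$ are $\aleph_1$-saturated. We also use the following results.

**(Q1)** (Hardy–Ramanujan) The number of partitions of $m$ satisfies $m^{-O(1)}e^{\pi\sqrt{2m/3}}\le\operatorname{part}(m)\le e^{\pi\sqrt{2m/3}}$.

**(Q2)** (Pouzet; see [6]) The profile of an infinite structure is nondecreasing.

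**(Q3)** (Pouzet [14]) Suppose that, for every well-quasi-order $Q$, the $Q$-labelled members of a hereditary class are well-quasi-ordered by embeddings that do not decrease labels. Then the class is defined by finitely many forbidden substructures.

**(Q4)** [15, 16, 17] The letter-count vectors of a regular language form a Presburger-definable set. Every Presburger-definable subset of $\mathbb N^d$ is a finite disjoint union of sets $v_0+\mathbb Nv_1+\dots+\mathbb Nv_m$, with $v_1,\dots,v_m\in\mathbb N^d$ linearly independent.

**(Q5)** (Chen–Fox–Lyndon; Radford [18]) Every word over a linearly ordered alphabet is uniquely a nonincreasing concatenation of Lyndon words. It is the lexicographically largest shuffle of these factors.

**(Q6)** [2, Theorem 1.1] If the members of a hereditary class of ordered structures have monomorphic decompositions into boundedly many intervals, then its profile is eventually a polynomial.

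## 3. Cells and blocks

A *block* of $M$ is a linearly ordered family of pairwise disjoint tuples of equal length with the following property. Any two increasing finite sequences of its members, of the same length, have the same type over the complement of the union of the family. It suffices to check this for at most $k$ members and $k$ parameters.

A structure is *celled* if its signature contains an equivalence relation whose classes, the *cells*, have size at most some fixed $w$. Every structure is celled by equality.

For cells $X,Y$, write $X\simeq_tY$ if $F\cup X\cong F\cup Y$ whenever $F$ is a union of at most $t$ cells other than $X$ and $Y$. This relation is first-order definable.

It is also transitive. Let $X\simeq_tY\simeq_tW$ be distinct cells, and let $F$ avoid $X$ and $W$. If $F$ avoids $Y$, the conclusion is immediate. If $F=F'\sqcup Y$, then
$$F'\cup Y\cup X\cong F'\cup W\cup X\cong F'\cup W\cup Y.$$

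Let $\simeq$ be the intersection of all the $\simeq_t$. A *class* of cells means a $\simeq$-class. Three facts follow from the definition.

- The isomorphism type of a finite union of cells depends only on how many cells it takes from each class.
- Equivalent cells remain equivalent in any union of cells containing them.
- Cells enumerated by members of one block are equivalent.

When cells are points, the classes form the coarsest monomorphic decomposition.

**Lemma 5.** *The cells of an infinite class $B$ can be enumerated and ordered so as to form a block.*

*Proof.* Let $A\subseteq B$ be finite and nonempty, and let $F$ be a finite set of cells outside $B$. By compactness, it suffices to arrange $A$ as a sequence indiscernible over $F$.

Fix $X\in A$. Add finitely many cells to $B\cup F$ to obtain a substructure in which no cell of $F$ is equivalent to $X$. In this substructure let $B'\supseteq B$ be the class of $X$, and let $F'\supseteq F$ be the finite set of remaining cells.

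Choose a finite $A'$ with $A\subseteq A'\subseteq B'$ and $|A'|>|F'|$, large enough that no cell of $F'$ is equivalent to $X$ in $F'\cup A'$. Then $A'$ is a class of $F'\cup A'$.

By Ramsey's theorem, some $A''\subseteq B'$ with $|A''|=|A'|$ can be arranged indiscernibly over $F'$. There is an isomorphism $f:F'\cup A'\to F'\cup A''$. The class $f(A')$ has more than $|F'|$ cells, so it meets $A''$. It therefore contains $A''$, and hence equals $A''$. Pull the arrangement back along $f$. ∎

**Lemma 6.** *There is $t$, depending only on the signature and $w$, such that every $\simeq_t$-class with at least $t$ cells contains at most $2k+1$ classes. Consequently the union of an infinite class is definable.*

*Proof.* Suppose that for each $t$ there is a counterexample, and choose $2k+2$ pairwise inequivalent cells in its offending $\simeq_t$-class. In a nonprincipal ultraproduct $M$, the resulting $2k+2$ cells lie in one infinite class $B$. Arrange $B$ as a block, and write $\bar b_V$ for the enumeration of a cell $V$.

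Let $X<Y$ be the middle two of the chosen cells. We find a first-order property of $(X,Y)$ that implies $X\simeq Y$ in every celled structure. By Łoś's theorem this is a contradiction.

Let $J$ be the interval $[X,Y]$ of $B$, and let $O$ be the complement in $M$ of its union. There are at least $k$ cells of $B$ on each side of $J$.

*Case 1: $\bar b_X\bar b_Y\equiv_O\bar b_Y\bar b_X$.* Take an increasing sequence of $k$ members of $B$. By an increasing map we can move any two adjacent terms to $X,Y$, and the other terms outside $J$. So adjacent transpositions, and hence all permutations, preserve the type of the sequence over the complement of $B$. Thus some automorphism exchanges $X$ and $Y$ and fixes all other points. This property is first-order and implies $X\simeq Y$.

*Case 2: otherwise.* Suppose a permutation of one cell of $J$ preserves its type over $O$. Then it extends by the identity to an automorphism, because any $k-1$ parameters outside that cell can be moved into $O$ by an increasing map fixing the cell.

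Choose a finite $P\subseteq O$ such that $\bar b_X\bar b_Y\not\equiv_P\bar b_Y\bar b_X$, and such that every permutation of $\bar b_X$ preserving its type over $P$ preserves its type over $O$. Call an enumeration of a cell *good* if it has the type of $\bar b_X$ over $P$. For $V\in J$, every good enumeration of $V$ is the image of $\bar b_V$ under an automorphism supported on $V$.

For arbitrary cells, write $V\prec W$ if they have enumerations with $\bar v\bar w\equiv_P\bar b_X\bar b_Y$. By the preceding paragraph, $\prec$ agrees with $<$ on $J$. For a cell $V\subseteq O$ we have $X\prec V\iff Y\prec V$, since $\bar b_X\equiv_O\bar b_Y$. Hence
$$J=\{X,Y\}\cup\{V:X\prec V\text{ and }Y\not\prec V\}.$$

So $J$, its order and its good enumerations are definable from parameters. Consider the statement that, for some parameters, these formulas define a linearly ordered set of cells containing $X$ and $Y$, that each of these cells has a good enumeration, and that every choice of good enumerations gives a block. This is first-order, since only $k$ cells and $k$ parameters need be checked at a time. It holds in $M$ and implies $X\simeq Y$.

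For the last assertion, an infinite class lies in a $\simeq_t$-class containing finitely many classes. It is therefore a $\simeq_{t'}$-class for large $t'$. ∎

**Proof of Theorem 4.** Suppose $M$ has no finite monomorphic decomposition. Take points as cells, and take $t$ from Lemma 6. Each $\simeq_t$-class contains finitely many classes, so there are points $x_0,x_1,\dots$ that are pairwise not $\simeq_t$-equivalent.

For $m<n$, let $\bar u_{mn}$ consist of $x_m$, $x_n$ and at most $t$ points witnessing their inequivalence. By Ramsey's theorem, we may assume that these tuples have equal length and that the type of any $k$ of them depends only on the order pattern of their indices.

The substructure on $\bigcup\bar u_{mn}$ has infinitely many classes. Its isomorphism type is determined by finitely many types of bounded length, so it belongs to a finite list depending only on the signature. Keep the minimal members of this list, one from each class of mutually embeddable structures. ∎

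## 4. Structures of slow growth

Put $\Phi_M(n)=\sum_{m\le n}\varphi_M(m)$. Call $M$ *fast* if, for some $c$, we have $\Phi_M(n)\ge n^{-c}e^{\beta\sqrt n}$ for all large $n$. Otherwise call $M$ *slow*. Slowness passes to substructures. It also survives naming finitely many points, which multiplies $\Phi_M$ by at most a polynomial.

A block is *definable* if its union, and the partition of that union into members, are definable. Call $M$ *tame* if it is the disjoint union of a finite set and finitely many infinite definable blocks.

**Theorem 7.** *Every slow $\aleph_1$-saturated structure is tame.*

All lower bounds in the proof come from the next lemma.

**Lemma 8.** *Let $C\subseteq M$ be finite and let $K$ be a positive integer. Suppose that, for all $j,n\ge1$, the partitions $\lambda$ with $j$ parts and sum $|\lambda|\le n$ can be assigned sets $C\subseteq A(\lambda)\subseteq M$ that are pairwise nonisomorphic over $C$ and satisfy $|A(\lambda)|\le h|\lambda|+Kj$. Then $M$ is fast.*

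*Proof.* Let $m=\lfloor n/h\rfloor$. A partition of $m$ is determined by the multiplicities of $1,\dots,K$ together with the partition $\lambda$ obtained by subtracting $K$ from each larger part. So at least $\operatorname{part}(m)/(m+1)^K-1$ nonempty partitions $\lambda$ satisfy $|\lambda|+Kj\le m$, where $j$ is the number of parts.

At least a fraction $1/m$ of them have the same $j$. Their sets $A(\lambda)$ have size at most $n$, and at most $n^{|C|}$ of these sets share an isomorphism type. Apply (Q1). ∎

### 4.1 Limit types

A family of $s$-tuples is *large* if it has infinitely many pairwise disjoint members. Otherwise some finite set meets all its members, so the families that are not large form an ideal.

A *limit type* of $M$ is a type $p$ over $M$ such that, for each finite $A\subseteq M$, the realizations of $p|A$ in $M$ form a large family. It is *supported on* a family $\mathcal F$ if this remains true for the realizations in $\mathcal F$. It is supported on a subset of $M$ if it is supported on the tuples from that subset.

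A downward directed collection of large families extends to an ultrafilter of large families. This ultrafilter determines a limit type supported on every family in the collection.

Call $M$ *$r$-finite* if it has finitely many limit types of each arity $1,\dots,r$. Every structure is $0$-finite.

**Until the end of §4.3, $M$ is infinite, slow, $\aleph_1$-saturated and $(r-1)$-finite, where $1\le r\le k$.** Limit types of arity less than $r$ are called *short*.

**Lemma 9.** *There is a finite $C_0\subseteq M$ such that every short type $p$ has the following properties.*

*(a) No other limit type has the same restriction to $C_0$.*

*(b) For finite $A$, the number of members of a disjoint family of realizations of $p|C_0$ that fail to realize $p|A$ is bounded in terms of $|A|$.*

*(c) If $\bar a\equiv_{C_0}\bar a'$, then substituting $\bar a'$ for $\bar a$ turns $p|C_0\bar a$ into $p|C_0\bar a'$.*

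*Proof.* Choose a finite $D$ on which the short types have distinct restrictions. We claim that there is $K$ such that, whenever $|A|\le k-1$, at most $K$ members of any disjoint family of realizations of $p|D$ fail to realize $p|A$.

Suppose not. Then there are tuples $\bar a$ of length $k-1$ with two arbitrarily long disjoint families of realizations of $p|D$, such that members of different families have different types over $\bar a$. Indeed, take failures for one family and realizations of $p|D\bar a$ for the other. By saturation, both families can be taken infinite for a single $\bar a$. They support two different limit types extending $p|D$, a contradiction.

An atomic formula containing a variable has at most $k-1$ parameters. So (a) and (b) hold for any finite $C_0\supseteq D$.

For each $p$, put $2K+1$ disjoint realizations of $p|D$ into $C_0$. An atomic formula over $M$ then belongs to $p$ exactly when most of these tuples satisfy it. This gives (c). ∎

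From now on, parameter sets called $A$ or $C$ are finite and contain $C_0$.

Let $p,p'$ be short. By (c), all pairs with $\bar x\models p|A$ and $\bar y\models p'|A\bar x$ have the same type over $A$, and they are all the realizations of that type. They form a large family. As $A$ varies, these types define a limit type $p\otimes p'$. The operation is associative wherever it is defined. It is also symmetric, in the following sense.

**(S)** *If each $\bar x_i$ realizes a short type $p_i$ over $A\bar x_1\cdots\bar x_{i-1}$, for $1\le i\le m$, then each $\bar x_i$ realizes $p_i$ over $A$ and all the other tuples.*

For $m=2$, take $n$ realizations of $p_1|A$ and $n$ realizations of $p_2|A$, all disjoint. By (b), all but $O(n)$ of the $n^2$ pairs $(\bar u,\bar v)$ satisfy both $\bar u\models p_1|A\bar v$ and $\bar v\models p_2|A\bar u$. Such a pair has the type of $\bar x_1\bar x_2$ over $A$, so (c) gives the claim. The general case follows by induction, applying the case of two tuples to $\bar x_i,\bar x_m$ over $A$ and the rest.

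We need some terminology.

- A nonempty set of size less than $r$ is *generic over $A$* if an enumeration of it realizes $p|A$ for some short $p$.
- A nonempty set of size at most $r$, disjoint from $A$, *splits over $A$* if it is a disjoint union of nonempty sets $X_1,X_2$, with $X_1$ generic over $A$ and $X_2$ generic over $AX_1$. Otherwise it is *tied over $A$*. In particular, singletons are tied.
- A *product type* is a type of arity $r$ obtained from some $p\otimes p'$ by permuting variables. There are finitely many product types.

These properties of a set depend only on its joint type with $A$ over $C_0$. Being generic or splitting passes to smaller parameter sets. An $r$-tuple splits over $A$ exactly when it realizes the restriction to $A$ of a product type. We say that a limit $r$-type $q$ splits, or is tied, over $A$ according as the realizations of $q|A$ do.

For each $A$, fix a finite $A^*\supseteq A$ such that **every nonempty set of size less than $r$ that avoids $A^*$ is generic over $A$**. Such a set exists because a large family of nongeneric tuples would support a limit type, and so would contain a generic tuple.

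Let $H_C$ be the hypergraph on $M\setminus C^*$ whose edges are the sets tied over $C$. It is quantifier-free definable over $C^*$.

**Lemma 10.** *The connected components of $H_C$ have bounded size.*

*Proof.* We first show that all degrees are finite. Otherwise the sunflower lemma gives infinitely many edges $X\sqcup Y_i$, with $X$ nonempty and the $Y_i$ nonempty and pairwise disjoint. The set $X$ is generic over $C$, and some $Y_i$ avoids $(CX)^*$. That edge splits over $C$, a contradiction.

Suppose the component sizes are unbounded. Deleting a finite set $W$ removes only finitely many edges, so there are arbitrarily large connected sets avoiding $W$. A connected set can be grown from a point one edge at a time, gaining at most $h$ points per step. So for each $i\ge1$ there is a connected set avoiding $W$ whose size lies in $(h(i-1),hi]$. By the pigeonhole principle, one size $a_i$ in this range works for every finite $W$.

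Given a partition $\lambda$, choose connected sets of sizes $a_{\lambda_1},a_{\lambda_2},\dots$ in turn, each avoiding the earlier sets and all edges that meet them. Let $A(\lambda)$ be their union with $C^*$. The component sizes of the induced hypergraph determine $\lambda$, and $|A(\lambda)|\le h|\lambda|+|C^*|$. By Lemma 8, $M$ is fast, a contradiction. ∎

### 4.2 Types tied over a fixed set

Let $U$ be the union of finitely many disjoint infinite blocks. A *truncation* $M'$ consists of $M\setminus U$ and $k$ members of each block. Moving entries within one block at a time shows:

**(T)** *Every tuple of length at most $k$ in $M$ has the same type over $M\setminus U$ as some tuple in $M'$.*

This has two consequences. A limit type supported on $M\setminus U$ is determined by its restriction to $M'$. A block of $M'$ disjoint from $U$ is a block of $M$.

**Lemma 11.** *Suppose $r\le h$. For each $C$ there are finitely many disjoint infinite definable blocks of $r$-tuples, with union $U$ disjoint from $C^*$, such that:*

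*(a) every $r$-element edge of $H_C$ that meets $U$ is a member of one of these blocks;*

*(b) only finitely many limit $r$-types tied over $C$ are supported on $M\setminus U$.*

*Proof.* Put $Z=C^*$, and let $w$ bound the component sizes of $H_C$. Call $N$ *admissible* if it contains $Z$ and is a substructure of an elementary extension of $M$. Its finite substructures containing $Z$ embed in $M$ over $Z$. The formulas defining $H_C$ therefore define a hypergraph on $N\setminus Z$ with components of size at most $w$.

Name the points of $Z$. Make $N$ celled by taking these components and the points of $Z$ as cells. An isomorphism over $Z$ between unions of cells automatically preserves cells. Take $t$ from Lemma 6. An *$r$-class* is a class of cells of size $r$.

*Claim. There is $d$ such that, in every admissible structure, at most $d$ of the $r$-classes have more than $d$ cells.*

Suppose not, and fix $j,n$. By Lemma 6, some admissible structure has $r$-classes $B_1,\dots,B_j$ that are as large as we wish and pairwise not $\simeq_t$-equivalent.

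Start with $Z$ and $t+2$ cells from each $B_i$. While cells from two different $B_i$ are $\simeq_t$-equivalent in the current substructure, add at most $t$ cells witnessing their inequivalence. Each step strictly refines an equivalence relation on $\{1,\dots,j\}$, so there are at most $j-1$ steps. The resulting set $A_0$ has size at most $|Z|+w(2t+2)j$.

Let $b_i$ be the number of cells in the $\simeq_t$-class of $A_0$ that contains its cells from $B_i$. Renumber so that $b_1\ge\dots\ge b_j$. For a partition $\lambda_1\ge\dots\ge\lambda_j$ of sum at most $n$, form $A(\lambda)$ by adding $\lambda_i$ new cells of $B_i$ to $A_0$, for each $i$.

On the cells of $A_0$, the relation $\simeq_t$ is the same in $A(\lambda)$ as in $A_0$. Indeed, new cells in a witness can be replaced by unused old cells of the same $B_i$. So the sizes of the $\simeq_t$-classes of $A(\lambda)$ are the numbers $b_i+\lambda_i$, together with a fixed multiset. These sizes determine $\lambda$. Since $|A(\lambda)|=|A_0|+r|\lambda|$ and $r\le h$, Lemma 8 gives a contradiction. This proves the claim.

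In particular, $M$ has finitely many infinite $r$-classes. They are definable blocks by Lemmas 5 and 6. Let $U$ be their union. Then (a) holds, because their cells are components of size $r$. Let $M'$ be a truncation. By the claim, some $L\ge k$ bounds the number of cells in the finite $r$-classes of $M$.

Let $q_1,\dots,q_j$ be distinct types as in (b). There is an admissible structure
$$N=M\cup I_1\cup\dots\cup I_j$$
in which each $I_i$ is an infinite block of realizations of $q_i$, and each of these realizations is a cell. To see this, take a finite $A\supseteq Z$. The realizations of $q_i|A$ are edges of $H_C$ and form a large family. We may therefore choose arbitrarily many for each $i$, lying in pairwise different components that avoid $A$. Ramsey's theorem makes each of the $j$ sequences indiscernible over $A$ and the other sequences. Now apply compactness.

By the claim, the $I_i$ lie in at most $d$ classes of $N$. Each such class $B$ is a block, by Lemma 5. The cells of $B$ that lie in $M$ are equivalent in $M$, so at most $L$ of them lie in $M'$.

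For a cell of $B$ outside $M$, the type of its block enumeration over $M'$ is determined by its position relative to these cells. The $q_i$ have distinct restrictions to $M'$, by (T). Hence $j\le d(L+1)\,r!$, which proves (b). ∎

### 4.3 One set of parameters suffices

**Lemma 12.** *Suppose $r\le h$. There is a finite $C$ over which every limit $r$-type other than the product types is tied.*

*Proof.* Suppose not.

*Step 1: an array.* A nonproduct limit $r$-type differs from each product type on at most $k-1$ parameters. It is therefore tied over $C_0\bar a$ for some tuple $\bar a$ of a fixed length.

Build finite groups of points in succession. Let $A$ be the union of $C_0$ and the earlier groups. Choose a nonproduct limit $r$-type $q$ that splits over $A$, and a tuple $\bar a$ as above. The next group consists of $\bar a$ and arbitrarily many disjoint realizations of $q|A\bar a$, called *petals*.

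Apply the product Ramsey theorem within the groups, then Ramsey's theorem to the groups, and then saturation. This gives tuples $\bar a_i$ and petals $\bar b_{ij}$ in $M$, for $i\in\mathbb Q$ and $j\in\mathbb N$. Their joint types over $C_0$ are invariant under increasing maps on the indices $i$ and, separately for each $i$, on the indices $j$.

Remove from the $\bar a_i$ the coordinates that do not depend on $i$, and add them to $C_0$ to form $C_1$. By construction and indiscernibility, $C_1$ and all the tuples are now pairwise disjoint. Put $G_i=\bar a_i\cup\bigcup_j\bar b_{ij}$. Then:

(i) $\bar b_{ij}$ is tied over $C_1\bar a_i$;

(ii) $\bar b_{ij}$ splits over $C_1D$ for every finite $D\subseteq\bigcup_{i'<i}G_{i'}$.

Form $C$ by adding to $C_1$ the tuple $\bar a_i$ and $k$ petals of $G_i$, for $k$ indices $i<0$ and $k$ indices $i>1$. Call $i$ *middle* if $0<i<1$.

For middle $i$, any $k-1$ points from the other groups have the same type over $C_1G_i$ as some points of $C$. Lemma 9(c) therefore gives:

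(iii) if $i$ is middle, $X,Y\subseteq G_i$ are finite, and $X$ is generic (respectively, splits) over $CY$, then the same holds over $CYD$ for every finite subset $D$ of the other groups.

*Step 2: the petals of middle groups split over $C$.* These petals all have the same type over $C$. Suppose they are tied over $C$, and apply Lemma 11 to $C$.

If infinitely many petals of a middle group $G_i$ avoid $U$, they support a limit type as in Lemma 11(b). Different groups give different types, by (i) and (ii). So all but finitely many middle groups have a petal that meets $U$ and avoids $C^*$. By Lemma 11(a), one of the blocks, say $B$, contains petals from infinitely many groups.

Let $m=|\bar a_i|+1$. Choose petals $P_0,\dots,P_m$ in $B$ from groups with indices $i_0<\dots<i_m$. Put $A=C_1\cup(\bar a_{i_0}\setminus\bigcup B)$, which is disjoint from $B$.

By (ii) and (S), each of $P_1,\dots,P_m$ splits over $A$ and the other $m-1$. Since $B$ is a block, the same is true of any $m$ members of $B$. Choose $m$ members that include $P_0$ and all members meeting $\bar a_{i_0}$. Then $P_0$ splits over $C_1\bar a_{i_0}$, contradicting (i).

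*Step 3: counting.* For middle $i$, choose a minimal subtuple $\bar a'_i$ of $\bar a_i$ such that $\bar b_{ij}$ is tied over $C\bar a'_i$. Use the same coordinates for all $i$. By Step 2 this subtuple is nonempty.

Every nonempty proper subset of $\bar b_{ij}$ is generic over $C\bar a'_i$. This holds for the petals avoiding $(C\bar a'_i)^*$, and hence for all petals by indiscernibility.

Define a hypergraph on the union of the middle groups. Its edges are the sets $Y\sqcup X$ with enumerations $\bar y\bar x\equiv_C\bar a'_i\bar b_{ij}$. For such an edge:

- $X$ is tied over $CY$;
- $X$ splits over $CY'$ for every $Y'\subsetneq Y$;
- every nonempty proper subset of $X$ is generic over $CY$.

We show that each edge lies in one group. Suppose $X$ meets $G_i$.

If $X\not\subseteq G_i$, put $X_1=X\setminus G_i$ and $X_2=X\cap G_i$. Then $X_1$ is generic over $CY$, and by (iii) $X_2$ is generic over $CYX_1$. So $X$ splits over $CY$, which is false.

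If $X\subseteq G_i$ but $Y\not\subseteq G_i$, then $X$ splits over $C(Y\cap G_i)$. By (iii) it splits over $CY$, which is again false.

Given a partition $\lambda$ with $j$ parts, choose $j$ middle groups. From the $l$-th take its tuple $\bar a'_i$ and $\lambda_l$ petals, and let $A(\lambda)$ be the union of all these with $C$. The induced hypergraph is preserved by isomorphisms over $C$, and its components have sizes $|\bar a'_i|+r\lambda_l$. Since $r\le h$, Lemma 8 shows that $M$ is fast, a contradiction. ∎

### 4.4 Proof of Theorem 7

Finite structures are tame. We prove, by downward induction on $r=k,\dots,1$, that every infinite slow $\aleph_1$-saturated $(r-1)$-finite structure $M$ is tame. The case $r=1$ is the theorem.

*Base case: $r=k$.* Put $Z_0=C_0^*$ and consider the components of $H_{C_0}$. They have bounded size by Lemma 10. Each nonempty set $X$ of size less than $k$ that avoids $Z_0$ realizes over $C_0$ a unique short type $\ell(X)$, whose variables we index by $X$. If $X$ splits over $C_0$ as $X_1\sqcup X_2$, then $\ell(X)=\ell(X_1)\otimes\ell(X_2)$, by Lemma 9(a).

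Now let $X$ have size at most $k$, avoid $Z_0$, and meet at least two components. Then $X$ is not an edge, so it splits. Splitting repeatedly, we see that its type over $C_0$ is the restriction of $\ell(X_1)\otimes\dots\otimes\ell(X_m)$, where every $X_i$ is tied and so lies in one component. By associativity and (S), we may group the factors by component. The product of the factors in a component $V$ is $\ell(X\cap V)$. Hence:

$(*)$ the type of $X$ over $C_0$ is determined by the types over $C_0$ of its intersections with the components.

For $0\le i<k$, let $Z_{i+1}$ be the union of $Z_i^*$ and the components meeting it. Let $\sigma$ be a permutation of $M$ that fixes $Z_k$ pointwise and maps each component onto a component by an isomorphism over $C_0$. We claim that $\sigma$ is an automorphism.

It suffices to show that $\sigma$ preserves the type of each set $X$ of size at most $k$. If $X$ avoids $Z_0$, this follows from $(*)$. Otherwise $X$ misses one of the $k$ layers $Z_{i+1}\setminus Z_i$. Put $X'=X\setminus Z_i$, which we may assume is nonempty. Both $X'$ and $\sigma X'$ have size less than $k$ and avoid $Z_{i+1}$, so both are generic over $Z_i$. They have the same type over $C_0$, and hence over $Z_i$ by Lemma 9(a). This proves the claim.

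The components outside $Z_k$ have finitely many isomorphism types over $C_0$. By the claim, each type that occurs infinitely often gives a definable block. Only finitely many points remain, so $M$ is tame.

*Inductive step: $r\le h$.* Take $C$ from Lemma 12 and $U$ from Lemma 11. Let $M'$ be a truncation, with its finitely many points in $U$ named. Then $M'$ is slow. It is definable in $M$, so it is $\aleph_1$-saturated.

Every limit type of $M'$ comes from a limit type of $M$ supported on $M\setminus U$. In arities less than $r$ there are finitely many of these. In arity $r$, each is a product type or is tied over $C$, so there are finitely many by Lemma 11(b). Thus $M'$ is $r$-finite, and it is tame by induction.

The infinite blocks of $M'$ contain no named points, so they avoid $U$. By (T) they are blocks of $M$. Together with the blocks forming $U$, they show that $M$ is tame. ∎

## 5. Proof of Theorem 1

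Suppose some structure $M$ with age contained in $\mathscr C$ is fast. Then (Q2) gives $\varphi_{\mathscr C}(n)\ge\Phi_M(n)/(n+1)$, so (b) holds. Assume from now on that all such structures are slow.

**Step 1: finitely many descriptions.** Let $M$ be infinite and $\aleph_1$-saturated, with age contained in $\mathscr C$. By Theorem 7, it consists of a finite set $Z$ and definable blocks $B_1,\dots,B_d$, with tuples of lengths $r_1,\dots,r_d$. For $\nu\in\mathbb N^d$, let $M(\nu)\in\mathscr C$ consist of $Z$ and $\nu_l$ members of each $B_l$. Its isomorphism type depends only on $\nu$.

Expand $M$ to $M^\#$ by naming $Z$, adding a predicate for each block, and adding the equivalence relation "in the same member". A labelled finite substructure of $M^\#$ is described by a partial labelling of $Z$ and by $d$ words. The letters of the $l$-th word are partial labellings of $\{1,\dots,r_l\}$. Embeddings of these words induce embeddings of the substructures. By Higman's lemma and (Q3), the age of $M^\#$ is defined by finitely many forbidden substructures.

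Consider the sentence saying that these substructures are absent, that all named points are present, and that each equivalence class in the $l$-th predicate has $r_l$ points. It holds in $M^\#$, and its finite models are the expansions of the structures $M(\nu)$.

Substitute the definitions of the added relations into this sentence. We obtain formulas $\theta(\bar z)$ and $\psi_l(x,\bar z)$ in the original signature such that $M\models\exists\bar z\,\theta$ and, for every finite structure $A$,
$$A\models\theta(\bar c)\quad\Longrightarrow\quad A\cong M(\nu),\ \text{ where }r_l\nu_l=|\psi_l(A,\bar c)|.\tag{1}$$

As $M$ varies, at most countably many formulas $\theta_1,\theta_2,\dots$ arise. For each, fix an associated structure $M_i$ and formulas $\psi_{i,l}$.

There is $m$ such that every member of $\mathscr C$ of size at least $m$ satisfies $\exists\bar z\,\theta_i$ for some $i\le m$. Otherwise an ultraproduct of counterexamples would be infinite and $\aleph_1$-saturated, would have age contained in $\mathscr C$, and would satisfy none of these sentences.

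**Step 2: codes.** For $i\le m$, call $(i,\nu)$ a *code* of a finite structure $A$ if some $\bar c$ satisfies $\theta_i$ in $A$ and yields $\nu$ as in (1). A code determines $A$ up to isomorphism. The set of codes of $A$ is a finite isomorphism invariant, and it is nonempty for all large $A\in\mathscr C$.

Fix $i$ and $i'$. We show that the relation "$(i',\nu')$ is a code of $M_i(\nu)$" is Presburger-definable in $(\nu,\nu')$.

Identify the points of $M_i(\nu)$ with the positions of the word
$$z_1\cdots z_{|Z|}\,(a_{1,1}\cdots a_{1,r_1})^{\nu_1}\cdots(a_{d,1}\cdots a_{d,r_d})^{\nu_d}.$$
Whether a relation holds at given positions depends only on their letters and on the relative order, including equalities, of the block members containing them. So the relations of $M_i(\nu)$ are first-order definable in the word, uniformly in $\nu$.

Decorate the word with marks for a tuple $\bar c$ satisfying $\theta_{i'}$, and with marks for the sets defined by the $\psi_{i',l}(x,\bar c)$. Correctness of the decoration is a first-order condition, so the correctly decorated words form a regular language. Both $\nu$ and $\nu'$ are linear functions of the letter counts. The assertion follows from (Q4).

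**Step 3: counting.** By Step 2, for each $i$ the set
$$S_i=\{\nu:(i,\nu)\text{ is the lexicographically least code of }M_i(\nu)\}$$
is Presburger-definable. Every large member of $\mathscr C$ is isomorphic to $M_i(\nu)$ for exactly one pair $(i,\nu)$ with $\nu\in S_i$.

The size of $M_i(\nu)$ is an affine function of $\nu$ with positive coefficients. By (Q4), the series $\sum_n\varphi_{\mathscr C}(n)x^n$ is therefore a polynomial plus finitely many terms $x^a/\prod_s(1-x^{b_s})$, with all $b_s\ge1$. This proves (a).

**Sharpness.** A *loose path* is a $k$-uniform hypergraph formed by a sequence of edges in which consecutive edges share exactly one vertex and all other pairs are disjoint. Regard a single vertex as a path with no edges. Disjoint unions of loose paths form a hereditary class.

A path with $j$ edges has $1+hj$ vertices. So the profile counts the partitions of $n$ into parts $1,1+h,1+2h,\dots$, and it is not polynomially bounded. A member is determined by $n$ and the positive edge counts of its components, whose sum is at most $n/h$. The profile is therefore at most
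$$\sum_{m\le n/h}\operatorname{part}(m)\le(n+1)e^{\beta\sqrt n}.\qquad∎$$

## 6. Proof of Theorem 2

We may assume that $R$ is infinite. It realizes finitely many types of each length. Let $R_k$ be the structure on the same set with one relation for each type of length at most $k$. By Theorem 1, it suffices to find $k$ with $\varphi_{R_k}=\varphi_R$. This is immediate if the arities are bounded, so suppose that the kernel $K$ is finite.

**Step 1: each finite $H\subseteq R$ has a copy avoiding any given finite subset of $R\setminus K$.** We include a proof of this known property of kernels.

Let $R\cup\{\infty\}$ be the one-point compactification of the discrete set $R$. Let $G$ be the set of maps $f:R\to R\cup\{\infty\}$ with the following property. For all finite $H,W\subseteq R$ there is an embedding $e:H\to R$ such that $e(x)=f(x)$ when $f(x)\ne\infty$, and $e(x)\notin W$ otherwise.

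The set $G$ is closed in the product topology, hence compact. Its members are injective where they are finite. With the convention $f(\infty)=\infty$, it is a monoid under composition.

Let $x\notin K$. Every finite subset of $R$ embeds in $R\setminus\{x\}$, so by compactness some $g\in G$ omits $x$ from its range. If $\infty\notin Gx$, then $Gx$ is finite, so $g$ permutes it. This is impossible because $x\in Gx$.

Thus every point outside $K$ is sent to $\infty$ by some member of $G$. Composing at most $|H|$ such maps sends $H$ into $K\cup\{\infty\}$, which proves the assertion.

**Step 2: finitely many families cover the age.** By Step 1, we can choose copies of members of the age that are pairwise disjoint outside $K$, with as many repetitions as we wish. Ramsey's theorem and compactness then give a structure on $K\cup(\mathbb Q\times V)$, with $V$ countable, that has the same age as $R$. In it, increasing partial maps of $\mathbb Q$ induce partial isomorphisms over $K$.

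Fix $C\subseteq K$. A finite set $S\subseteq\mathbb Q\times V$ is described by the word listing its nonempty fibres in order. The letters are the nonempty finite subsets of $V$. Order this alphabet so that every nonempty set of letters has a largest element.

Call two words equivalent if the corresponding sets $C\cup S$ are isomorphic over $C$. In each equivalence class, the *leading word* is the lexicographically largest of the longest words.

Let $u,v$ be leading words, and let $w$ be their largest shuffle. We show that $w$ is leading. If $w'$ is equivalent to $w$, then its set can be partitioned into two sets whose words $u',v'$ are equivalent to $u,v$. So $w'$ has length at most $|u|+|v|$. If equality holds, then $|u'|=|u|$ and $|v'|=|v|$, and $w'$ is a shuffle of $u'\le u$ and $v'\le v$. Hence $w'\le w$.

By (Q5), the multiset of Lyndon factors of $w$ is the sum of those of $u$ and $v$. So the leading words form a submonoid of the free commutative monoid on the Lyndon words.

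If infinitely many Lyndon words occurred in this submonoid, it would contain $d$ linearly independent elements for every $d$. There would then be $\Omega(n^d)$ inequivalent sets of size at most $n$, for every $d$. This contradicts the polynomial bound on the profile.

So all leading words have the form $\ell_1^{\nu_1}\cdots\ell_d^{\nu_d}$ for fixed words $\ell_1,\dots,\ell_d$. Letting $C$ vary, we cover the age by finitely many families $A_C(\nu)$.

**Step 3: bounding the arity.** The number $N_H(A_C(\nu))$ of subsets of $A_C(\nu)$ isomorphic to a given $H$ is a linear combination of products $\prod_i\binom{\nu_i}{m_i}$. It is therefore a polynomial in $\nu$.

For each pair $C,C'$, apply Hilbert's basis theorem to the ideal generated by all the differences $N_H(A_C(\nu))-N_H(A_{C'}(\nu'))$. We obtain $k$ such that two members of the age with equal counts $N_H$ for all $|H|\le k$ have equal counts for every $H$. Such members are isomorphic. Thus finite sets isomorphic in $R_k$ are isomorphic in $R$, and $\varphi_{R_k}=\varphi_R$. ∎

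## 7. Proof of Theorem 3

The ordered $k$-uniform hypergraphs whose edges are pairwise disjoint intervals form a hereditary class. Its members correspond to compositions into parts $1$ and $k$, so its profile is $g_k$.

For the lower bound, suppose $\varphi_{\mathscr C}$ is not eventually a polynomial.

**Step 1: an indiscernible structure.** In a finite ordered structure $A$, call consecutive points $x<y$ a *cut* if the increasing bijection $A\setminus\{y\}\to A\setminus\{x\}$ is not an isomorphism. The cuts divide $A$ into intervals that form a monomorphic decomposition. By (Q6), members of $\mathscr C$ have arbitrarily many cuts.

Each cut has a witness $\bar w$ of length at most $k-1$, avoiding $[x,y]$, such that $x\bar w\not\equiv y\bar w$. Extract an indiscernible sequence $(x_i,y_i,\bar w_i)_{i\in\mathbb Q}$ with these witness properties and with $x_i<y_i<x_j$ for $i<j$.

Its entries form a structure $M$ with age contained in $\mathscr C$. The domain of $M$ consists of finitely many constant entries and a set $\mathbb Q\times V$, with $V$ finite. Increasing partial maps of $\mathbb Q$ induce partial isomorphisms fixing the constants. We call $i$ the *index* of the point $(i,v)$.

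Each line $\mathbb Q\times\{v\}$ is increasing or decreasing in the index. For two lines, compare $(i,u)$ with $(j,v)$, first for $i<j$ and then for $i>j$. If the two answers agree, one line lies entirely below the other. If they differ, the lines have the same direction and are *interlaced*: points with different indices are ordered by their indices, in that direction.

Interlacing is an equivalence relation. Call the unions of its classes *tracks*. The *shape* of a finite subset of $\mathbb Q\times V$ lists its numbers of points in the tracks.

**Step 2: a minimal witness.** Consider a nonempty open interval $I\subseteq\mathbb Q$, a finite set $C\subseteq M\setminus(I\times V)$, and $r$-element sets $S,S'\subseteq I\times V$ of equal shape such that
$$|C|+r\le k,\qquad C\cup S\not\cong C\cup S'.$$
Such data exist. Take $I=\mathbb Q$, and separate $x_0\bar w_0$ and $y_0\bar w_0$ into constant and nonconstant entries; the points $x_0$ and $y_0$ lie in the same track. Choose the data with $r\ge1$ minimal.

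From now on all sets lie in $I\times V$. The *colour* of an $r$-set $S$ is the isomorphism type of $C\cup S$. Each point of $C$ lies above or below the whole of each track restricted to $I$. So if $T$ and $T'$ have equal shape, any isomorphism $C\cup T\to C\cup T'$ fixes $C$ and preserves tracks and colours.

We prove the following claim.

*For every $N\ge r$ there are at least $g_r(N)$ sets $T$ of size $N$, all of one shape, such that the structures $C\cup T$ are pairwise nonisomorphic.*

This suffices. For $n<k$ the required bound is $1$. For $n\ge k$, put $N=n-|C|$. If $1\le j\le n/k$, then $j\le N/r$ and $N-(r-1)j\ge n-(k-1)j$. Hence $g_r(N)\ge g_k(n)$.

If $r=1$, two lines in one track have different colours. Fix $N$ indices and choose one of the two lines at each. This gives $2^N=g_1(N)$ sets. Assume now that $r\ge2$.

**Step 3: sets with several indices.** Call an $r$-set *spread* if it uses at least two indices. Write a spread set as $S_1\sqcup S_2$, with both parts nonempty and all indices of $S_1$ below those of $S_2$.

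Its colour does not change when $S_1$ is replaced by a set of the same shape whose indices are below those of $S_2$. Otherwise we could add $S_2$ to $C$ and shrink $I$, contradicting the minimality of $r$. The symmetric statement holds for $S_2$.

Fix one line in each track. By two such replacements, every spread set has the colour of a set of the same shape that lies on the fixed lines and has $r$ distinct indices. That colour depends only on the word listing the tracks in order of index. It does not change when the first $r-1$ or the last $r-1$ letters are permuted. For $r\ge3$ these permutations generate the symmetric group. So one of the following holds.

(A) Spread sets of equal shape have equal colour.

(B) $r=2$, and for two different tracks $s,s'$ the words $ss'$ and $s's$ have different colours.

**Step 4: counting.** Let $e_1+\dots+e_m=r$ with all $e_s\ge1$, and let $N_1+\dots+N_m=N$ with $N_s\ge e_s\lfloor N/r\rfloor$. Then
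$$\sum_{0\le j\le N/r}\ \prod_{s=1}^m\binom{N_s-je_s+j}{j}\ \ge\ \sum_{0\le j\le N/r}\binom{N-jr+j}{j}=g_r(N).\tag{2}$$
Indeed, $\binom{u+j}{j}$ counts the vectors in $\mathbb N^{j+1}$ with sum $u$. Every vector with sum $u_1+\dots+u_m$ is a sum of vectors with sums $u_1,\dots,u_m$.

*Case (B).* Take the sets on the two fixed lines given by words with $N_1=\lfloor N/2\rfloor$ letters $s$ and $N_2=\lceil N/2\rceil$ letters $s'$. The colours of pairs from different tracks determine the word. We obtain
$$\binom N{N_1}=\sum_j\binom{N_1}j\binom{N_2}j$$
nonisomorphic structures. This is at least $g_2(N)$, by (2) with $e_1=e_2=1$.

*Case (A).* One of $S,S'$ has a colour different from that of the spread sets of its shape. It has the form $\{i\}\times W$ with $|W|=r$. Let $e_1,\dots,e_m$ be its numbers of points in the tracks that it meets, and fix $N_1,\dots,N_m$ as in (2).

The only $r$-subsets of $I\times W$ that are not spread are the full fibres $\{i'\}\times W$. So full fibres are recognized by their shape and colour.

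For $0\le j\le N/r$, take $j$ full fibres. In the $s$-th track, distribute $N_s-je_s$ further points of $I\times W$ among the $j+1$ gaps determined by these fibres. Give all the further points distinct new indices.

The resulting sets all have the same shape. Their isomorphism types determine $j$ and all the distributions. Their number is the left side of (2), which proves the claim and the theorem. ∎
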